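\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{cor}{Corollary}
\newtheorem*{conj}{Conjecture}
\newtheorem*{remark}{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ddb}{\sqrt{-1}\partial\overline\partial}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Res}{Res}

\title[Lang's conjecture in nonpositive bisectional curvature]{\bf Lang's conjecture for compact K\"ahler manifolds with nonpositive bisectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a compact K\"ahler manifold with nonpositive bisectional curvature either is Kobayashi hyperbolic or contains a flat, totally geodesic complex torus. It is hyperbolic exactly when all its subvarieties are of general type. This confirms a conjecture of Lang for these manifolds, in every dimension and with no assumption on the fundamental group. The main step is a theorem on recurrent entire curves in projective manifolds with nef cotangent bundle.
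\end{abstract}
\maketitle

\section{\bf{Introduction}}

For a compact Riemann surface, three conditions agree: it receives no nonconstant holomorphic map from $\C$, it receives none from an elliptic curve, and its canonical bundle is positive. The first condition is transcendental, while the other two are algebraic.

In any dimension, a nonconstant holomorphic map from $\C$ is called an entire curve. By Brody's theorem \cite{Bro}, a compact complex space is Kobayashi hyperbolic if and only if it contains no entire curve. Lang \cite{La} proposed that this property is always algebraic. Below, subvarieties are closed, irreducible and of positive dimension.

\begin{conj}
For a projective variety $X$, the following are equivalent: $X$ is Kobayashi hyperbolic; every subvariety of $X$ is of general type; every holomorphic map from an abelian variety to $X$ is constant.
\end{conj}

The hard part is to produce a special compact subvariety from an entire curve. The classical case is the following theorem of Green \cite{G}, which has its roots in the work of Bloch \cite{Bl}.

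\begin{theorem}\label{green}
A subvariety of a compact complex torus is Kobayashi hyperbolic if and only if it contains no translate of a positive dimensional subtorus.
\end{theorem}

McQuillan \cite{Mc} settled the case of surfaces of general type with $c_1^2>c_2$. There are also strong results when the fundamental group has a big linear representation; see \cite{CDY}. In the other direction, Wu and Yau \cite{WY} showed that a projective manifold with a K\"ahler metric of negative holomorphic sectional curvature has ample canonical bundle, and Guenancia \cite{Gu} showed that all its subvarieties are of general type. The preprint \cite{O} proves ampleness for all hyperbolic compact K\"ahler manifolds. These last three results concern manifolds which are hyperbolic from the start.

The intrinsic counterpart of a submanifold of a torus is a compact K\"ahler manifold with nonpositive bisectional curvature. Yau conjectured the following structure theorem. It was proved by Wu and Zheng \cite{WZ} for real analytic metrics and by Liu \cite{L} in general.

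\begin{theorem}\label{liu}
A compact K\"ahler manifold $M$ with nonpositive bisectional curvature has a finite cover which is a holomorphic and metric bundle of flat tori over a compact K\"ahler manifold $N$ with $c_1(N)<0$. The dimension of $N$ equals both the Kodaira dimension of $M$ and the maximal rank of the Ricci tensor.
\end{theorem}

This finds the tori which fill up $M$, but it leaves the case $c_1(M)<0$ untouched. Such a manifold may or may not be hyperbolic. A smooth ample surface in an abelian threefold can contain an elliptic curve. On the other hand, a generic theta divisor of dimension at least two is hyperbolic, although its holomorphic sectional curvature vanishes in some direction at every point \cite[Example 1.2]{HLWZ}. Moreover, $M$ can be simply connected \cite{Mo}, so neither the Albanese map nor the fundamental group is available.

In this paper we prove Lang's conjecture for the whole class. By a \emph{flat torus} in $M$ we mean the image of a holomorphic, isometric and totally geodesic immersion of a flat compact complex torus of positive dimension.

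\begin{theorem}\label{main}
For a compact K\"ahler manifold $(M,g)$ with nonpositive bisectional curvature, the following are equivalent.
\begin{enumerate}
\item $M$ is Kobayashi hyperbolic.
\item Every subvariety of $M$, including $M$, is of general type.
\item Every holomorphic map from a compact complex torus to $M$ is constant.
\item $M$ contains no flat torus.
\end{enumerate}
If $M$ is projective, the same equivalences hold for every subvariety $X\subset M$, possibly singular, in place of $M$.
\end{theorem}

\begin{cor}\label{closing}
If a compact K\"ahler manifold with nonpositive bisectional curvature admits a holomorphic isometric immersion of $\C$, then it contains a flat torus.
\end{cor}

Corollary \ref{closing} solves a K\"ahler version of the flat closing problem. In the Riemannian case, Bangert and Schroeder \cite{BS} proved that a closed real analytic manifold of nonpositive sectional curvature has a compact $k$-flat as soon as it has a $k$-flat. Their proof depends on analyticity. Here the metric is only smooth, and the sectional curvature may take both signs.

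A projective variety $X$ is algebraically hyperbolic if there is $\epsilon>0$ such that every curve $C\subset X$ of geometric genus $g(C)$ satisfies $2g(C)-2\geq\epsilon\deg C$. Demailly \cite{D1} showed that this property follows from (1) and excludes nonconstant maps from abelian varieties. He conjectured that it is equivalent to (1). Since a flat torus in a projective manifold is the image of an abelian variety, we obtain

\begin{cor}
A projective manifold with a K\"ahler metric of nonpositive bisectional curvature is Kobayashi hyperbolic if and only if it is algebraically hyperbolic.
\end{cor}

The main step uses no metric. The group $\C$ acts by translation of the variable on the space of holomorphic maps $\C\to M$, which carries the compact-open topology. A \emph{minimal family} is a nonempty compact invariant set of entire curves in which every orbit is dense. All curves in a minimal family have the same Zariski closure.

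\begin{theorem}\label{nef}
Let $M$ be a projective manifold with nef cotangent bundle. Then the Zariski closure of a minimal family in $M$ is not of general type.
\end{theorem}

Together with Lemma \ref{family} below, this gives

\begin{cor}\label{finsler}
Let $M$ be a projective manifold whose tangent bundle has a continuous Finsler norm with plurisubharmonic logarithm. If all subvarieties of a subvariety $X\subset M$ are of general type, then $X$ is Kobayashi hyperbolic.
\end{cor}

This covers manifolds with semiample cotangent bundle, and projective manifolds with a Hermitian metric of nonpositive bisectional curvature.

\begin{remark}
We do not prove that every entire curve lies in a flat torus. That would be the Green--Griffiths conjecture for these manifolds.
\end{remark}

As in \cite{Bl} and \cite{GG}, the proof of Theorem \ref{nef} studies the Zariski closures $Z_k$ of the $k$-jets of the curves. They form an algebraic differential system. Two things have to be controlled. One is the degree of the bundle of free directions of the system, whose role was brought out by Demailly \cite{D2}. The other is the contribution of the singularities to the residues of the Bott connection, as in the work of McQuillan \cite{Mc} and Brunella \cite{Bru} on surfaces. Their arguments use the resolution of singularities of foliations, which is not available in general. The key point here is that $Z_k$ carries a natural nef class, and that $\dim Z_k$ minus its numerical dimension is nonincreasing in $k$. Once this number is constant, the degree above vanishes and almost every curve misses the singularities.

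To pass from Theorem \ref{nef} to a flat torus, we extend the splitting in Theorem \ref{liu} to singular subvarieties. The Ricci flow of \cite{L} is replaced by the twisted K\"ahler--Einstein equation used in \cite{WY} and \cite{Gu}.

\section{\bf{Preliminaries}}

\textbf{Nef line bundles}

We refer to \cite{Laz} for standard facts on positivity. Let $L$ be a nef line bundle on an irreducible projective variety $Z$ of dimension $d$, and let $A$ be ample. The numerical dimension $\nu(L)$ is the largest $\nu$ with $L^\nu\cdot A^{d-\nu}>0$. It is unchanged by surjective pullback, and it does not increase under restriction to a subvariety.

Suppose that $\pi:Z'\to Z$ is a surjective morphism of irreducible projective varieties with $\dim Z'=d+e$, and that $H$ is nef and $\pi$-ample. Then
\begin{equation}\label{nu}
\nu(\pi^*L+H)\geq\nu(L)+e.
\end{equation}
Indeed, for $\nu=\nu(L)$ we have $(\pi^*L+H)^{\nu+e}\cdot\pi^*A^{d-\nu}\geq H^e\cdot\pi^*(L^\nu\cdot A^{d-\nu})>0$.

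\begin{lemma}\label{big}
Assume that $Z$ is smooth and $\nu=\nu(L)<d$. Let $B$ be a nef or effective divisor with $B\cdot L^\nu\cdot A^{d-\nu-1}=0$. Then for each positive integer $c$, the divisor $aL+A-cB$ is big for all large $a$.
\end{lemma}

\begin{proof}
Put $N=aL+A$, so that $N^d\geq a^\nu$. The hypothesis gives
$$(aL+A')^{d-1}\cdot B=O(a^{\nu-1})$$
for every fixed ample $A'$. If $B$ is nef, we conclude by Siu's inequality $\vol(N-cB)\geq N^d-cd\,N^{d-1}\cdot B$; see \cite[Theorem 2.2.15]{Laz}.

If $B$ is effective, choose $A_1$ such that $A_1$ and $A_1+B$ are very ample. For $0\leq i<cq$ we have $h^0(B,qN-iB)\leq h^0(B,q(N+cA_1))$, since the difference of the two divisors is very ample. The restriction sequences give
$$h^0(q(N-cB))\geq h^0(qN)-cq\,h^0(B,q(N+cA_1)).$$
Thus $\vol(N-cB)\geq N^d-cd\,(N+cA_1)^{d-1}\cdot B$, which is positive for large $a$.
\end{proof}

\textbf{Jets}

Let $M^n$ be a projective manifold with nef cotangent bundle $\Omega_M$. Let $J_k$ be the space of $k$-jets of maps $(\C,0)\to M$. Local algebraic coordinates $x_j$ on $M$ give fiber coordinates $x_j^{(i)}$, $1\leq i\leq k$, on $J_k$. We give $x_j^{(i)}$ the weight $i$. The polynomials of weight at most $k$ in these variables, constants included, form a vector bundle $\cE_k$ on $M$. It has a filtration whose quotients are tensor products of symmetric powers of $\Omega_M$ \cite{GG}. Hence $\cE_k$ is nef.

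Write $\PP(\cE_k)$ for the bundle of one dimensional quotients, and $H_k$ for its nef tautological line bundle. The constant polynomial $1$ is a section of $H_k$. Evaluation embeds $J_k$ as a closed subset of the locus where this section is nonzero. Let $M_k$ be the closure of $J_k$ in $\PP(\cE_1)\times_M\cdots\times_M\PP(\cE_k)$, let $M_0=M$, and put
$$L_k=H_1+\cdots+H_k.$$
Here and below we omit pullbacks from the notation. Then $L_k$ is nef, it has a section with no zero on $J_k$, and $H_{k+1}$ is relatively ample for $M_{k+1}\to M_k$.

\medskip

\textbf{Minimal families}

\begin{lemma}\label{family}
Let $M$ be projective, and let $\|\cdot\|$ be a continuous Finsler norm on $TM$ with plurisubharmonic logarithm. Then $\Omega_M$ is nef, and every subvariety which is not Kobayashi hyperbolic contains a minimal family.
\end{lemma}

\begin{proof}
On any compact curve mapping to $M$, a line subbundle of the pullback of $TM$ inherits a metric of nonpositive curvature. So $\Omega_M$ is nef.

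If $X\subset M$ is not hyperbolic, Brody's lemma gives an entire curve $f$ in $X$ with $\|f'\|$ bounded. The function $\log\|f'\|$ is subharmonic and bounded above on $\C$, hence constant. Therefore the set of entire curves in $X$ with $\|f'\|\equiv1$ is nonempty. It is compact and invariant, so it contains a minimal family by Zorn's lemma.
\end{proof}

The lemma applies to the norm of any metric with nonpositive bisectional curvature.

\section{\bf{The proof of Theorem \ref{nef}}}

Let $\cC$ be a minimal family and let $Y$ be its Zariski closure. Since $\C$ is abelian, $\cC$ carries an invariant Borel probability measure $\mu$. By minimality, $\mu$ has full support. ``Almost every curve'' refers to $\mu$.

For $f\in\cC$, let $Z_k\subset M_k$ be the Zariski closure of the image of the jet map $j_kf:\C\to J_k$. It is irreducible. Since all orbits are dense, it does not depend on $f$. We have $Z_0=Y$, and the maps $Z_{k+1}\to Z_k$ are surjective.

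Let $K_k$ be the function field of $Z_k$ and let $K=\bigcup_kK_k$. Each $f\in\cC$ gives an embedding $h\mapsto h_f$ of $K$ into the field of meromorphic functions on $\C$. The total derivative is a derivation $D$ of $K$ with
$$(Dh)_f=(h_f)',\qquad DK_k\subset K_{k+1}.$$
If $x_1,\dots,x_n$ are local algebraic coordinates on $M$ at a point of $Y$, then $K_{k+1}$ is generated over $K_k$ by the $D^{k+1}x_j$.

\medskip

\textbf{The mean degree}

Call a smooth quasi-projective variety $U$ \emph{admissible} if it has a birational morphism to some $Z_l$, and $j_lf$ lifts to a holomorphic map $\C\to U$ for almost every $f$. We denote the lift by $f$ again. Every smooth projective $U$ with a birational morphism to $Z_l$ is admissible. For a divisor $E$ on an admissible variety, define
$$\deg E=\int_{\cC}\ \sum_{z\in[0,1)^2}\ord_z(f^*E)\,d\mu(f),$$
where we identify $\C$ with $\mathbb{R}^2$.

\begin{claim}\label{residue}
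The sum $\sum_{z\in[0,1)^2}|\ord_z(f^*E)|$ is bounded independently of $f$. Suppose that there is $a\in K$ such that, for almost every $f$,
$$\Res_z a_f=\ord_z(f^*E)\quad\text{for all }z\in\C.$$
Then $\deg E=0$.
\end{claim}

\begin{proof}
For the first statement, we may compactify $U$ over $Z_l$ and assume that $E$ is effective. Then $E$ is dominated by the pullback of an effective Cartier divisor on $Z_l$. No curve $j_lf$ is contained in that divisor. So the bound follows from Hurwitz's theorem and the compactness of $\cC$.

For the second statement, let $a\in K_l$ be regular outside the proper Zariski closed set $S\subset Z_l$. Each $f\in\cC$ has a radius $\rho\in[1,2]$ for which $j_lf$ maps the circle $|z|=\rho$ into $Z_l\setminus S$. The same radius works for nearby curves, with a uniform bound for $a$ on the circle. By compactness and invariance there is a constant $C$ with the following property. For every $f$, every point of $\C$ is the center of a circle with radius in $[1,2]$ on which $|a_f|\leq C$.

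Choose such a circle about each lattice point of $[0,R]^2$, where $R$ is a large integer. The union of the enclosed discs contains the square and lies in its $2$-neighborhood. Its boundary has length $O(R)$. The residue theorem and the first statement give
$$\sum_{z\in[0,R)^2}\ord_z(f^*E)=O(R)$$
for almost every $f$, uniformly. Integrating, we get $R^2\deg E=O(R)$.
\end{proof}

Taking $a=Dh/h$, we see that principal divisors have degree zero. So $\deg$ is defined for line bundles, and for vector bundles through the determinant. It is compatible with pullback and additive in exact sequences. It is nonnegative on effective divisors, hence on nef or big line bundles when $U$ is projective.

Let $A_0$ be an ample line bundle on $M$. Then
\begin{equation}\label{degrees}
\deg L_k=0,\qquad \deg A_0>0.
\end{equation}
The first statement holds because the curves stay in $J_k$. For the second, take a divisor in a multiple of $A_0$ which meets some curve of $\cC$ and does not contain $Y$. By Hurwitz's theorem it meets all nearby curves, and these have positive measure.

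In what follows, a \emph{bundle} is an algebraic vector bundle on an admissible variety. We freely pull bundles back to higher admissible varieties, and we regard generic fibers as vector spaces over $K$. Any $K$-subspace of a generic fiber is defined over some $K_l$. It becomes a subbundle after we resolve the associated rational map to a Grassmann bundle. A \emph{morphism} of bundles is a linear map of generic fibers which is holomorphic along almost every curve. We shall use two facts.

\begin{itemize}
\item[(a)] If a morphism $V\to V'$ is generically bijective, then $\deg V\leq\deg V'$.
\item[(b)] If $V$ is the pullback of a nef bundle on $M$ and a morphism $V\to V'$ is generically surjective, then $\deg V'\geq0$.
\end{itemize}

For (a), take the determinant. For (b), the quotient of $V$ by the kernel is a nef bundle on a projective admissible variety, and (a) applies to its map to $V'$.

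\medskip

\textbf{Stabilization}

Put $\nu_k=\nu(L_k|_{Z_k})$ and $\delta_k=\dim Z_k-\nu_k$. By (\ref{degrees}), $L_k|_{Z_k}$ is not big, so $\delta_k\geq1$. By (\ref{nu}), $\delta_{k+1}\leq\delta_k$.

For $k\geq1$, choose a transcendence basis $u_1,\dots,u_r$ of $K_k$ over $K_{k-1}$ among the $D^kx_j$. Differentiating the minimal polynomial of an element of $K_k$ over $K_{k-1}(u_1,\dots,u_r)$, we find
\begin{equation}\label{linear}
DK_k\subset K_k+K_k\,Du_1+\cdots+K_k\,Du_r.
\end{equation}
Thus $K_{k+1}=K_k(Du_1,\dots,Du_r)$, and $\dim Z_{k+1}-\dim Z_k$ is nonincreasing as well. Fix $k_0\geq1$ and integers $r,\delta$ such that
$$\dim Z_k-\dim Z_{k-1}=r,\qquad\delta_k=\delta\qquad\text{for all }k\geq k_0.$$
From now on $k\geq k_0$. Then
\begin{equation}\label{stable}
\nu_{k+1}=\nu_k+r.
\end{equation}
Also, the $Du_i$ are algebraically independent over $K_k$. The right side of (\ref{linear}) is the image of the generic fiber of $\cE_{k+1}|_{Z_k}$ in $K_{k+1}$. It defines a quotient bundle $Q_k$ of $\cE_{k+1}$ of rank $r+1$. The generic fiber of $Z_{k+1}\to Z_k$ is the corresponding linear space $\PP^r$.

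Let $S_k\subset Z_k$ be the Zariski closed set over which the fibers of $Z_{k+1}\to Z_k$ have dimension greater than $r$.

\begin{claim}\label{miss}
Almost every curve $j_kf$ misses $S_k$. Moreover, $\deg Q_k=0$.
\end{claim}

\begin{proof}
Take a smooth projective $Z$ with a birational morphism to $Z_k$, such that $Q_k$ is a quotient bundle on $Z$ and the preimage of $S_k$ is a divisor $E$. Let $A$ be ample on $Z$. We first show that
\begin{equation}\label{null}
B\cdot L_k^{\nu_k}\cdot A^{\delta-1}=0\qquad\text{for }B=E\text{ and for }B=\det Q_k.
\end{equation}

Let $S$ be an irreducible component of $S_k$. Some irreducible $S'\subset Z_{k+1}$ maps onto $S$ with $\dim S'\geq\dim S+r+1$. By (\ref{nu}) and (\ref{stable}),
$$\nu(L_k|_S)+r+1\leq\nu(L_{k+1}|_{S'})\leq\nu_{k+1}=\nu_k+r.$$
So $L_k$ has numerical dimension less than $\nu_k$ on $S$, and hence on every component of $E$. This proves (\ref{null}) for $E$.

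The map $\PP(Q_k)\to Z_{k+1}$ is birational, and $H_{k+1}$ pulls back to the tautological line bundle. Computing on $\PP(Q_k)$ and using (\ref{stable}) again,
$$0\leq\det Q_k\cdot L_k^{\nu_k}\cdot A^{\delta-1}=H_{k+1}^{r+1}\cdot L_k^{\nu_k}\cdot A^{\delta-1}\leq L_{k+1}^{\nu_k+r+1}\cdot A^{\delta-1}=0.$$
This proves (\ref{null}) for the nef line bundle $\det Q_k$.

In both cases, Lemma \ref{big} and (\ref{degrees}) give $0\leq c\deg B\leq\deg A$ for all positive integers $c$. Thus $\deg B=0$. For $B=E$, the invariance of $\mu$ then shows that almost every curve misses $E$.
\end{proof}

\textbf{Regularity along the curves}

Let $W_k$ be the normalization of $Z_k$, and let $W_k^\circ$ be the preimage of $Z_k\setminus S_k$. The quotient $Q_k$ is a rational section of a Grassmann bundle over $W_k$. Each of its limit values at a point of $W_k^\circ$ is an $r$-plane inside an $r$-dimensional fiber of $Z_{k+1}\to Z_k$. So there are only finitely many limit values. By Zariski's main theorem, $Q_k$ is a quotient bundle of $\cE_{k+1}$ on all of $W_k^\circ$.

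The variety $\PP(Q_k|_{W_k^\circ})$ is normal. It is finite and birational over the part of $Z_{k+1}$ above $Z_k\setminus S_k$. Therefore
\begin{equation}\label{bundle}
W_{k+1}\to W_k\ \text{ is the $\PP^r$-bundle }\PP(Q_k)\text{ over }W_k^\circ.
\end{equation}

By Claim \ref{miss}, almost every $f$ has the property that $j_if$ misses $S_i$ for all $i\geq k_0$. Fix such an $f$ and a point $z\in\C$. Let $p_i\in W_i^\circ$ be the value at $z$ of the lift of $j_if$. The local rings below are algebraic.

\begin{claim}\label{regular}
$D$ maps $\cO_{W_k,p_k}$ into $\cO_{W_{k+1},p_{k+1}}$, and $p_k$ is a smooth point of $W_k$.
\end{claim}

\begin{proof}
We adapt an argument of Seidenberg \cite{S1}. The ring $R=\bigcup_i\cO_{Z_i,j_if(z)}$ is stable under $D$ and has fraction field $K$. Let $\Gamma$ be a prime divisor of $W_{k+1}$ through $p_{k+1}$. By (\ref{bundle}), its successive pullbacks to $W_{k+2},W_{k+3},\dots$ are reduced prime divisors near $p_{k+2},p_{k+3},\dots$. Hence the order of vanishing along $\Gamma$ extends to a $\mathbb{Z}$-valued valuation of $K$. Its valuation ring $\cO_\Gamma$ is a discrete valuation ring containing $R$.

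Consider the ring homomorphism
$$\Phi:K\to K[[t]],\qquad\Phi(h)=\sum_{i\geq0}\frac{t^i}{i!}D^ih.$$
It maps $R$ into $\cO_\Gamma[[t]]$. Suppose that $h\in K_k$ is integral over $\cO_{Z_k,j_kf(z)}$. Then $\Phi(h)$ lies in the fraction field of $\cO_\Gamma[[t]]$ and is integral over this ring. The ring is regular, hence integrally closed. So $\Phi(h)\in\cO_\Gamma[[t]]$, and in particular $Dh\in\cO_\Gamma$.

As $\Gamma$ was arbitrary and $W_{k+1}$ is normal, $Dh$ is regular at $p_{k+1}$. The ring $\cO_{W_k,p_k}$ is a localization of the ring of all such $h$. This proves the first statement.

The section $1$ of $Q_k$ does not vanish at $p_k$, because $p_{k+1}$ lies over $J_{k+1}$. Complete it to a local frame $1,w_1,\dots,w_r$. This identifies a neighborhood of $p_{k+1}$ with an open subset of $W_k\times\C^r$. By (\ref{linear}), there are derivations $\xi_0,\dots,\xi_r$ of $K_k$ such that
$$Dh=\xi_0h+\sum_{i=1}^r w_i\,\xi_ih\qquad(h\in K_k).$$
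By the first statement, each $\xi_i$ preserves $\cO_{W_k,p_k}$. It therefore preserves the ideal of the singular locus \cite{S2}. So generators of this ideal satisfy, along $f$ near $z$, a homogeneous linear system of ordinary differential equations with holomorphic coefficients. If $p_k$ were singular, they would vanish at $z$, hence identically. This contradicts the Zariski density of $j_kf$.
\end{proof}

\textbf{The degree of the cotangent bundle}

Fix $k=k_0$. Let $U\subset W_{k+1}$ consist of the points lying over $J_{k+1}$ and over the smooth locus of $W_k^\circ$. By (\ref{bundle}) and Claims \ref{miss} and \ref{regular}, $U$ is admissible. On $U$ consider the bundles
$$G_0=\Omega_{W_{k+1}}\supset G_1=\Omega_{W_k}.$$
The quotient $G_0/G_1$ is the relative cotangent bundle of the affine part of $\PP(Q_k)$. Thus $G_0/G_1=Q_k/\cO\cdot1$. It has degree zero by Claim \ref{miss}, and it is a quotient of the nef bundle $\cE_{k+1}$. By (b), its quotients have nonnegative degree, so its subbundles have nonpositive degree. With (a), this gives

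\begin{itemize}
\item[(c)] If a morphism $V\to G_0/G_1$ is generically injective, then $\deg V\leq0$.
\end{itemize}

\begin{claim}\label{cotangent}
$\deg G_1\leq0$.
\end{claim}

\begin{proof}
Let $D$ act on the differentials of $K$ by $D(a\,dh)=Da\,dh+a\,d(Dh)$. It maps the generic fiber of $G_1$ to that of $G_0$. Along a curve $f$, the same formula defines $D$ on meromorphic sections of $f^*G_1$, with $Da=a'$ for a meromorphic coefficient $a$. Applying Claim \ref{regular} to local coordinates on $W_k$, we see that
\begin{equation}\label{hol}
D\text{ maps holomorphic sections of }f^*G_1\text{ to holomorphic sections of }f^*G_0
\end{equation}
for almost every $f$.

On generic fibers, define
$$G_{i+1}=\{\alpha\in G_i:D\alpha\in G_i\}\qquad(i\geq1).$$
These are $K$-subspaces, and we regard them as subbundles. The operator $D$ induces injective $K$-linear maps $G_i/G_{i+1}\to G_{i-1}/G_i$. By (\ref{hol}) they are morphisms. Composing them and using (c), we obtain
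$$\deg(G_i/G_{i+1})\leq0\qquad(i\geq1).$$

The sequence $G_i$ is eventually equal to a subbundle $G_\infty$, which is stable under $D$. Suppose $G_\infty\neq0$. By (\ref{hol}), $D$ induces a holomorphic connection on $f^*\det G_\infty$ for almost every $f$. Take a nonzero rational section $s$ of $\det G_\infty$ and write $Ds=as$ with $a\in K$. Since the connection has no poles, $\Res_z a_f=\ord_z(f^*s)$ at every $z$. Claim \ref{residue} gives $\deg G_\infty=0$. The claim follows by additivity.
\end{proof}

We can now finish. For $0\leq i\leq k$, let $N_i\subset G_1$ be the subbundle generically spanned by $dK_i$. Then $N_k=G_1$. For a local function $h$ on $M$ and $1\leq i\leq k$, the chain rule gives
$$d(D^ih)\equiv\sum_j\frac{\partial h}{\partial x_j}\,d(D^ix_j)\pmod{N_{i-1}}.$$
So $dh\mapsto d(D^ih)$ defines a generically surjective morphism $\Omega_M\to N_i/N_{i-1}$. By (b), $\deg(N_i/N_{i-1})\geq0$. Hence Claim \ref{cotangent} implies
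\begin{equation}\label{last}
\deg N_0\leq0.
\end{equation}

Suppose that $Y$ is of general type, and let $\widetilde Y$ be a resolution. For some $q>0$ there is a nonzero section of $K_{\widetilde Y}^q\otimes A_0^{-1}$. The dominant rational map from the smooth locus of $W_k$ to $\widetilde Y$ is defined outside a set of codimension two. So on this locus the section pulls back to a nonzero holomorphic section of
$$(\Lambda^{\dim Y}\Omega_{W_k})^{\otimes q}\otimes A_0^{-1}.$$
It takes values in $(\det N_0)^q\otimes A_0^{-1}$. Therefore $q\deg N_0\geq\deg A_0>0$, which contradicts (\ref{last}). This proves Theorem \ref{nef}.\qed

\section{\bf{The proof of Theorem \ref{main}}}

\begin{prop}\label{torus}
Let $M$ be a projective manifold with a K\"ahler metric $\omega$ of nonpositive bisectional curvature. Let $Y\subset M$ be a subvariety which is not of general type. Then $Y$ contains an entire curve. If no proper subvariety of $Y$ contains an entire curve, then $Y$ contains a flat torus.
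\end{prop}

We write $m=\dim Y$ and prove the proposition through two claims.

\begin{claim}\label{split}
There is a nonzero holomorphic subbundle $F\subset TY_{\rm reg}$ which is parallel and flat for the connection of $TM|_{Y_{\rm reg}}$.
\end{claim}

\begin{proof}
Let $Y'\to Y$ be the relative canonical model of a resolution of $Y$ \cite{BCHM}. Then $Y'$ has canonical singularities, $K_{Y'}$ is ample over $Y$, and $Y'\to Y$ is an isomorphism over $Y_{\rm reg}$. Let $\iota:Y'\to M$ be the induced map.

Since $\Omega_M$ is nef, $M$ has no rational curves. So every rational curve in $Y'$ is contracted by $\iota$ and has positive $K_{Y'}$-degree. By the cone theorem, $K_{Y'}$ is nef. It is not big, so $K_{Y'}^m=0$.

For $A_0$ ample on $M$, the class $K_{Y'}+\epsilon\iota^*A_0$ is ample for every rational $\epsilon>0$. Hence $K_{Y'}$ has a smooth metric whose curvature $\theta$ makes $\theta+\iota^*\omega$ a K\"ahler form. Let $dV$ be the volume form on $Y'_{\rm reg}$ defined by this metric. By \cite{EGZ} and \cite{P}, there is a bounded function $\varphi$, smooth on $Y'_{\rm reg}$, such that
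$$\omega'=\theta+\iota^*\omega+\ddb\varphi\geq0,\qquad(\omega')^m=e^\varphi dV.$$
On $Y'_{\rm reg}$, $\omega'$ is a K\"ahler metric with
$$Ric(\omega')=-\omega'+\iota^*\omega.$$

We use the following theorem of \cite{CC}. On a compact K\"ahler space with log terminal singularities, consider a singular K\"ahler metric in a K\"ahler class. If it has bounded potential, bounded volume density with respect to $dV$, and Ricci curvature bounded below on the regular locus, then it dominates a smooth K\"ahler form. This applies to $\omega'$.

Let $h\geq0$ be the Hermitian endomorphism of $TY'_{\rm reg}$ which represents $\iota^*\omega$ with respect to $\omega'$. By the theorem just quoted, $h$ is bounded. Write $\Delta=\frac12\sum(\nabla_i\nabla_{\overline i}+\nabla_{\overline i}\nabla_i)$ in a unitary frame $e_i$ for $\omega'$. The Ricci endomorphism of $\omega'$ is $h-1$, so the Bochner formula for $\iota$ reads
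\begin{equation}\label{bochner}
\Delta h=P+h^2-h,
\end{equation}
where
$$\langle Pv,v\rangle=\sum_i\Big(|\nabla d\iota(e_i,v)|^2-R^M(\iota_*e_i,\overline{\iota_*e_i},\iota_*v,\overline{\iota_*v})\Big)\geq0.$$

Let $\lambda$ be the largest eigenvalue of $h$. Since $\omega'$ dominates a K\"ahler form, there is a smooth function $\chi\leq0$ on $Y'_{\rm reg}$ which tends to $-\infty$ at the singular set and satisfies $\ddb\chi\geq-\omega'$. For $\epsilon>0$, the function $\lambda+\epsilon\chi$ attains its maximum. At a maximum point, extend a top eigenvector by radial parallel transport. Then (\ref{bochner}) gives $\lambda^2-\lambda\leq\epsilon m$ there. Letting $\epsilon\to0$, we get $h\leq1$ everywhere.

Thus $\rho=1-h$ is nonnegative. Since $\varphi$ is bounded, each integral of $(\omega')^i\wedge\iota^*\omega^{m-i}$ over $Y'_{\rm reg}$ equals the corresponding intersection number. Therefore
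$$\int_{Y'_{\rm reg}}\det\rho\,(\omega')^m=\int_{Y'_{\rm reg}}(\omega'-\iota^*\omega)^m=(2\pi)^mK_{Y'}^m=0.$$
So $\rho$ has a nonzero kernel at every point. By (\ref{bochner}),
$$\Delta\rho=-P+h\rho\leq\rho.$$

We now apply Hamilton's strong maximum principle \cite{H}, as in \cite[Section 3]{L}. The sum $s_l$ of the $l$ smallest eigenvalues of $\rho$ satisfies $\Delta s_l\leq s_l$ in the barrier sense. Hence $s_l$ is either positive or identically zero, and $F=\ker\rho$ has constant rank. For a smooth local section $v$ of $F$, differentiating $\rho v=0$ twice gives
$$-\langle Pv,v\rangle=\langle(\Delta\rho)v,v\rangle=\sum_i\Big(\langle\rho\nabla_iv,\nabla_iv\rangle+\langle\rho\nabla_{\overline i}v,\nabla_{\overline i}v\rangle\Big).$$
Both sides must vanish. So $F$ is parallel for $\omega'$, and for $v\in F$,
$$\nabla d\iota(\cdot,v)=0,\qquad R^M(\iota_*\cdot,\overline{\iota_*\cdot},\iota_*v,\overline{\iota_*v})=0.$$
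This says that $\iota_*F$ is parallel and flat in $\iota^*TM$. Restrict it to $Y_{\rm reg}$.
\end{proof}

Let $\sigma:\widehat Y\to Y\subset M$ be the normalization. Let $Y^\circ\subset\widehat Y$ be the Zariski open set of smooth points at which $\sigma$ is an immersion, with the induced metric. The orthogonal projection of $TM|_{Y_{\rm reg}}$ onto $F$ is parallel, hence holomorphic and bounded. By Riemann's extension theorem, $F$ extends to $Y^\circ$ with the same properties.

Local parallel sections of $F$ generate local holomorphic isometries of $Y^\circ$. Their integral curves are geodesics of both $Y^\circ$ and $M$.

\begin{claim}\label{complete}
Every geodesic of $Y^\circ$ tangent to $F$ is defined for all time.
\end{claim}

\begin{proof}
Extend the initial unit vector to a parallel real vector field $v$ near the closure of a small ball $V\subset Y^\circ$. Define smooth maps
$$\Psi_s:V\to M,\qquad\Psi_s(x)=\exp^M_{\sigma(x)}(s\,\sigma_*v(x)).$$
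Let $V_s$ be the open set of those $x\in V$ whose geodesic exists in $Y^\circ$ on $[0,s]$. On $V_s$, the map $\Psi_s$ is a holomorphic isometric immersion into $Y$.

Fix $T>0$. For $s\leq T$, the second derivatives of $\Psi_s$ are uniformly bounded. So $\Psi_s$ is injective on a ball of fixed radius about each point of $V_s$. Hence $\Psi_s|_{V_s}$ is at most $C$-to-one, with $C$ independent of $s\leq T$.

Let $Y_\epsilon$ be the set of points of $Y$ within distance $\epsilon$ of $Y_{\rm sing}$ in $M$. By Lelong's monotonicity formula, $Y_{\rm sing}$ is covered by $O(\epsilon^{2-2m})$ balls of radius $\epsilon$, and each doubled ball meets $Y$ in volume $O(\epsilon^{2m})$. Thus $\vol(Y_\epsilon)=O(\epsilon^2)$.

If $x\notin V_T$, its geodesic spends the last $\epsilon$ units of its time of existence over $Y_\epsilon$. For small $\epsilon$ it follows that
$$\epsilon\vol(V\setminus V_T)\leq\int_0^T\vol\{x\in V_s:\Psi_s(x)\in Y_\epsilon\}\,ds\leq CT\vol(Y_\epsilon)=O(\epsilon^2).$$
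So $V_T$ is dense in $V$. By continuity, $\Psi_s$ is a holomorphic isometric immersion of all of $V$ into $Y$ for $s\leq T$.

Locally, the image of $\Psi_s$ is then a smooth branch of $Y$. Therefore $\Psi_s$ has a unique lift to $\widehat Y$, and the lift takes values in $Y^\circ$. As $\sigma$ is finite, these lifts form a normal family. By uniqueness they depend continuously on $s$. They extend all the geodesics to $[0,T]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{torus}]
By Claim \ref{complete}, the leaves of $F$ are complete flat K\"ahler manifolds. Through each point of $Y^\circ$, in each direction of $F$, we get a holomorphic, isometric and totally geodesic map $\C\to Y^\circ$. Call such a map an $F$-line. In particular, $Y$ contains an entire curve.

Now assume that no proper subvariety of $Y$ contains one. Given $p\in\widehat Y$, take $F$-lines $\ell_i$ with $\ell_i(0)\to p$. The maps $\sigma\circ\ell_i$ have unit speed and $\sigma$ is finite. So a subsequence converges to an entire curve $\ell:\C\to\widehat Y$ with $\ell(0)=p$.

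By assumption, $\ell$ is not contained in $\widehat Y\setminus Y^\circ$. Near a point which it maps into $Y^\circ$, it agrees with an $F$-line. By the identity theorem it is that $F$-line, and so $p\in Y^\circ$.

Thus $\widehat Y=Y^\circ$ is a compact K\"ahler manifold immersed in $M$. Its bisectional curvature is nonpositive by the Gauss equation, and its Ricci tensor vanishes on $F$. Theorem \ref{liu} gives a holomorphic isometric immersion of a positive dimensional flat torus into $\widehat Y$. Since the torus is flat, the Gauss equation shows that it is totally geodesic in $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that $M$ is not projective. Then $K_M$ is not ample, so the fibers in Theorem \ref{liu} have positive dimension. In this case all four conditions fail.

Let $M$ be projective and let $X\subset M$ be a subvariety. The implications $(1)\Rightarrow(3)\Rightarrow(4)$ are clear. The first part of Proposition \ref{torus} gives $(1)\Rightarrow(2)$.

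It remains to show that (2) and (4) both fail if $X$ is not hyperbolic. Choose a subvariety $Y\subset X$ of least dimension which contains an entire curve. By Lemma \ref{family}, $\Omega_M$ is nef and $Y$ contains a minimal family. By the choice of $Y$, the Zariski closure of this family is $Y$. Theorem \ref{nef} shows that $Y$ is not of general type, so (2) fails. By Proposition \ref{torus}, $Y$ contains a flat torus, so (4) fails.
\end{proof}

\end{document}
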